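# Critical values and $p$-adic $L$-functions for the Asai representation of $\mathrm{GL}(n)$ over CM fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Pi$ be a cohomological cuspidal automorphic representation of $\mathrm{GL}(n)$ over a CM field. We prove that the critical values of its twisted Asai $L$-function are algebraic with respect to a single Betti–Whittaker period. One edge value of a conjugate self-dual twist is excluded. When $\Pi$ is ordinary at $p$, we construct the $p$-adic Asai $L$-function, with the interpolation factors predicted by Coates and Perrin-Riou. We also treat small slopes. No self-duality is assumed, and $n$, the weight and $p$ are arbitrary. Both results were previously known only for $n=2$. A main step is a proof of the archimedean non-vanishing hypothesis for Flicker's integral.

## 1. Introduction

### 1.1. Setting

Let $F$ be a totally real field of degree $d$, and let $E/F$ be a CM extension with conjugation $c$ and norm $\mathrm{Nm}$. Let $n\ge2$, and put $b=n(n-1)/2$ and $\rho_i=\frac{n+1}2-i$. Let $\psi$ be the standard character of $\mathbb A_F/F$, equal to $e^{2\pi\mathrm ix}$ at the real places.

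Let $\Pi$ be a cuspidal automorphic representation of $\mathrm{GL}_n(\mathbb A_E)$. Assume that $\Pi_\infty\otimes M$ has nonzero relative Lie algebra cohomology for an irreducible algebraic representation $M$. Let $\mu=(\mu_\tau)_{\tau:E\to\mathbb C}$ be the highest weight of $M^\vee$.

For each real place $v$ of $F$, fix $\tau$ above $v$ and write $\mu_v=\mu_\tau$, $\mu'_v=\mu_{\bar\tau}$. By [Cl] there is an integer $w$ with $\mu_{v,i}+\mu'_{v,n+1-i}=w$, and $\Pi_v$ is induced from the characters $z^{\mu_{v,i}+\rho_i}\bar z^{\,w-\mu_{v,i}-\rho_i}$.

For a finite order Hecke character $\chi$ of $F$, let
$$L(s,\chi)=L(s,\Pi,\mathrm{As}\otimes\chi)$$
be the product of the Asai $L$-factors over all finite places. It has degree $n^2$. Varying $\chi$ covers both $\mathrm{As}^+$ and $\mathrm{As}^-$. The factor at a real place is
$$\Gamma_{\mathbb R}(s+w+\epsilon_v)^n\prod_{i<l}\Gamma_{\mathbb C}(m_{v,i,l}(s)),\qquad m_{v,i,l}(s)=s+w+\mu_{v,i}-\mu_{v,l}+l-i,$$
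where $\epsilon_v\in\{0,1\}$ and $(-1)^{\epsilon_v}=(-1)^{n-1+w}\chi_v(-1)$. Put
$$\kappa=\min_{v,i}(\mu_{v,i}-\mu_{v,i+1}),\qquad \mathcal J=\{-w-\kappa,\dots,-w\}.$$
The critical integers to the left of the centre are the $j\in\mathcal J$ such that
$$\chi_v(-1)=(-1)^{n+j}\quad\text{for all }v\mid\infty.\tag{1.1}$$
We call such a pair $(j,\chi)$ *critical*. The functional equation reduces the critical values to the right of the centre to these values for $\Pi^\vee$. For $j\in\mathcal J$ put
$$\mathcal E_\infty(j)=\prod_{v\mid\infty}\prod_{i<l}\frac{\Gamma(m_{v,i,l}(j))}{(2\pi\mathrm i)^{m_{v,i,l}(j)}}.$$
Call $\chi$ *exceptional* if $\Pi^\vee\cong\Pi^c\otimes(\chi|\cdot|^{-w})\circ\mathrm{Nm}$. Exceptional characters exist only if $\Pi$ is conjugate self-dual up to twist.

### 1.2. Results

Let $K\subset\mathbb C$ be a number field containing all conjugates of $E$ and the field of rationality of $\Pi_f$. Let $\Omega\in\mathbb C^\times$ be the bottom degree Betti–Whittaker period of $\Pi$. It is defined up to $K^\times$ in §6, using an archimedean generator that depends only on $E$ and $\mu$. Let $G(\chi)$ be the Gauss sum.

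**Theorem A.** *Let $(j,\chi)$ be critical. Exclude the case in which $n$ is even, $j=-w$ and $\chi$ is exceptional. Then $L(s,\chi)$ is regular at $j$, and for all $\sigma\in\mathrm{Aut}(\mathbb C/K)$,*
$$\sigma\left(\frac{\mathcal E_\infty(j)L(j,\chi)}{G(\chi)^b\,\Omega}\right)=\frac{\mathcal E_\infty(j)L(j,\chi^\sigma)}{G(\chi^\sigma)^b\,\Omega}.$$
*In particular this number lies in $K(\chi)$.*

Now fix any prime $p$ and an embedding $\overline{\mathbb Q}\to\overline{\mathbb Q}_p$. Let $\mathcal G$ be the narrow ray class group of $F$ modulo $p^\infty$. Let $\mathcal N:\mathcal G\to\mathbb Z_p^\times$ be the cyclotomic character, given on finite ideles by $\mathcal N(x)=|x|\,\mathrm N_{F/\mathbb Q}(x_p)$. Let $\Lambda=\mathcal O[[\mathcal G]][1/p]$, where $\mathcal O$ is the ring of integers of a sufficiently large finite extension of $\mathbb Q_p$.

A *refinement* of $\Pi$ consists of characters $\nu_{v,1},\dots,\nu_{v,n}$ of $E_v^\times=(E\otimes F_v)^\times$, for each $v\mid p$, such that $\Pi_v$ is a quotient of the normalized induction of $\nu_v$ from the lower triangular Borel subgroup. Put $t=\mathrm{diag}(p^{n-1},\dots,p,1)$ and
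$$\alpha(t)=\prod_{v\mid p}\prod_i\nu_{v,i}(t_i)|t_i|_{E_v}^{-\rho_i},\qquad \mu(t)=\prod_{\tau,i}t_i^{\mu_{\tau,i}},\qquad \varsigma=v_p(\alpha(t)\mu(t)).$$
Here $\alpha(t)\mu(t)$ is the normalized $U_p$-eigenvalue, and $\varsigma$ is its *slope*. Slope $0$ is Hida's condition of near ordinarity. Define a $b$-dimensional representation of the Weil group of $F_v$ by
$$V_v^+=\bigoplus_{2i\le n}\nu_{v,i}|_{F_v^\times}\ \oplus\bigoplus_{i<l,\ i+l\le n}\mathrm{Ind}_{E_v}^{F_v}(\nu_{v,i}\nu_{v,l}^c).$$
For critical $(j,\chi)$ with $\chi$ a character of $\mathcal G$, set
$$\mathcal L(j,\chi)=\frac{\mathcal E_\infty(j)}{\Omega}\left[\frac{L^{(p)}(s,\chi)}{\prod_{v\mid p}\gamma(s,V_v^+\otimes\chi_v,\psi_v)}\right]_{s=j}.$$
The superscript $(p)$ removes the Euler factors above $p$. We will see that $\mathcal L(j,\chi)$ is finite and algebraic. If (1.1) fails, set $\mathcal L(j,\chi)=0$.

**Theorem B.** *Let $\lambda\in\Lambda$ vanish at the finitely many characters $\chi\mathcal N^{1-w}$ of $\mathcal G$ with $\chi$ exceptional. If there are none, one may take $\lambda=1$.*

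1. *If $\varsigma=0$, there is a unique $L_p^\lambda\in\Lambda$ such that*
$$L_p^\lambda(\chi\mathcal N^j)=\lambda(\chi\mathcal N^j)\,\mathcal L(j,\chi)$$
*for all $j\in\mathcal J$ and all finite order characters $\chi$ of $\mathcal G$.*
2. *If $\varsigma<\kappa+1$, there is a unique distribution of order $\varsigma$ on $\mathbb Z_p^\times$ with the same interpolation property for all Dirichlet characters of $p$-power conductor, composed with $\mathcal N$.*

So in the ordinary case $L_p=L_p^\lambda/\lambda$ is a bounded measure, unless a twist of $\Pi$ is conjugate self-dual. In that case it has at most simple poles, at the points corresponding to $s=1$ in the unitary normalization. The factors at $p$ and $\infty$ are those conjectured in [CPR, Co]. The period $\Omega$ is automorphic. We do not compare it with the Deligne period of the conjectural Asai motive.

### 1.3. Previous work

For $n=2$, algebraicity is due to Ghate [Gh]. The $p$-adic $L$-function for $n=2$ is due to Loeffler–Williams [LW] when $F=\mathbb Q$ (see also [BGV]), and to Namikawa [Na] over CM fields.

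For general $n$, Grobner–Harris–Lapid [GHL] and Grobner–Lin [GL] treat conjugate self-dual $\Pi$ at $s=1$. Their critical value is, up to the functional equation, the one excluded from Theorem A. The function in [TA] interpolates Asai residues in ordinary families on unitary groups.

At the archimedean place, Wang [W] evaluated the Flicker–Rallis period on the minimal $K$-type, and Lin–She [LS] found a test vector there for the zeta integral. These papers motivated this one, but we do not use their formulas. For $n\ge3$ I know of no earlier algebraicity theorem for general $\Pi$, and of no cyclotomic $p$-adic Asai $L$-function.

### 1.4. Method

We interpret Flicker's integral as the cup product of a bottom degree cuspidal class and an Eisenstein class of degree $dn-1$. There are three local results.

* Section 2 compares the Asai zeta integral with an open orbit integral.
* Section 3 proves that the archimedean cohomological pairing is nonzero. The induction alternates between zeta integrals and Flicker–Rallis integrals.
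* Section 4 computes the dependence of this pairing on $j$, for every weight.

The use of open orbits and translation functors follows the Rankin–Selberg work [LLSS, LLS]. The Eisenstein classes and their integrality go back to [No, BKL, BCG], and we prove the version we need. The choice of level at $p$ follows the open orbit principle of [Lo].

## 2. The local integral and the open orbit

In this section $F$ is a local field of characteristic $0$, and $E=F\oplus F\delta$ is a quadratic étale algebra with $\delta^c=-\delta$. We need only the nonarchimedean case and the case $\mathbb C/\mathbb R$. Put $\psi_E(x+\delta y)=\psi(y)$. Additive measures are self-dual, and $dh=|\det h|^{-n}\prod dh_{il}$ on $H_n=\mathrm{GL}_n(F)$.

Let $N$ be the upper unipotent group and $\bar B$ the lower Borel subgroup. Put $\mathrm{Fl}_n=\bar B(E)\backslash\mathrm{GL}_n(E)$. Let $I(\nu)$ be the space of smooth functions on $\mathrm{GL}_n(E)$ with
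$$f(\bar bg)=\prod_i\nu_i(\bar b_{ii})|\bar b_{ii}|_E^{-\rho_i}f(g).$$
The Jacquet integral, defined by holomorphic continuation in $\nu$, is
$$W_f(g)=\int_{N(E)}f(ug)\,\psi_E\Big(-\sum u_{i,i+1}\Big)\,du.$$

Let $e_i$ be the standard row vectors, and let $\chi$ be a quasi-character of $F^\times$. Write $\chi(h)$ for $\chi(\det h)$ and $|h|$ for $|\det h|_F$. For Schwartz functions $\Phi$ on rows and $\phi$ on columns, put
$$\begin{aligned}
Z_n(\chi,W,\Phi)&=\int_{N(F)\backslash H_n}W(h)\Phi(e_nh)\chi(h)\,dh,\\
Z_n^*(\chi,W,\phi)&=\int_{N(F)\backslash H_n}W(h)\phi(h^{-1}\,{}^te_1)\chi(h)\,dh,\\
P_n(\chi,W)&=\int_{N(F)\backslash H_{n-1}}W(\mathrm{diag}(h,1))\chi(h)|h|^{-1}\,dh.
\end{aligned}$$
For $W=W_f$ and $\mathrm{Re}\,\chi\gg0$, these converge, are continuous in the data, and are holomorphic in $\nu$ [BP, §§2–3]. If $I(\nu)$ is tempered, $Z_n$ and $P_n$ converge and are continuous at $\mathrm{Re}\,\chi=1$. If $g_x\in H_n$ has last row $x$, then
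$$Z_n(\chi,W,\Phi)=\int_{F^n}\Phi(x)P_n(\chi,g_xW)\chi(g_x)|g_x|^{-1}dx.\tag{2.1}$$

**The functional equation.** Write $\gamma(\xi,\psi)$ for Tate's factor $\gamma(0,\xi,\psi)$. Set $\chi_E=\chi\circ\mathrm{Nm}$ and
$$\gamma_{ii}=\gamma(\chi\nu_i|_{F^\times},\psi),\qquad \gamma_{il}=\gamma(\chi_E\nu_i\nu_l^c,\psi_E)\quad(i<l).$$
Let $\widehat\Phi(y)=\int\Phi(x)\psi(xy)\,dx$. For irreducible $I(\nu)$, the integrals $Z_n$ and $Z_n^*$ continue meromorphically, and
$$Z_n^*(\chi|\cdot|^{-1},W,\widehat\Phi)=\pm\chi(-1)^{n(n-1)/2}\prod_{i\le l}\gamma_{il}\cdot Z_n(\chi,W,\Phi).\tag{2.2}$$
This is [BP, Theorem 1], or [JPSS] in the split case, applied to the twist by an extension of $\chi$ to $E^\times$. The correction factors in [BP] are absorbed by using $\psi_E$ in place of $\psi\circ\mathrm{Tr}$. Throughout this section, $\pm$ is independent of $\chi$, of the test data, and of unramified twists of $\nu$.

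**The involution.** Let $J$ be antidiagonal with alternating entries $\pm1$ and $J_{1n}=1$. The involution $g^\iota=J\,{}^tg^{-1}J^{-1}$ preserves $\bar B$, $N$ and the Whittaker character. Put $f^\iota(g)=f(g^\iota)$ and $\phi^\iota(x)=\phi(J\,{}^tx)$. Then $f^\iota\in I(\tilde\nu)$, where $\tilde\nu=(\nu_n^{-1},\dots,\nu_1^{-1})$. Substituting $h\mapsto h^\iota$ gives
$$Z_n^*(\chi,W_f,\phi)=Z_n(\chi^{-1},W_{f^\iota},\phi^\iota).\tag{2.3}$$

**Lowering the rank.** Let $m=n-1$, $\nu'=(\nu_1,\dots,\nu_m)$ and $u(z)=\begin{pmatrix}1_m&z\\0&1\end{pmatrix}$. Given $f'\in I(\nu')$ and $\phi\in C_c^\infty(E^m)$, define $f'\boxtimes\phi\in I(\nu)$, supported in the open cell $\mathrm{Fl}_m\times E^m$, by
$$(f'\boxtimes\phi)(\mathrm{diag}(g,1)u(z))=|\det g|_E^{-1/2}f'(g)\phi(z).$$
Put $\phi^\flat(y)=\int_{F^m}\phi(x+\delta y)\,dx$, and define $\Phi'$ by $\widehat{\Phi'}=\phi^\flat$. For $h\in H_m$, the substitution $z\mapsto hz$ in the Jacquet integral gives
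$$W_{f'\boxtimes\phi}(\mathrm{diag}(h,1))=|h|\,W_{f'}(h)\int_{E^m}\phi(z)\psi_E(-e_mhz)\,dz=|h|\,W_{f'}(h)\Phi'(e_mh).$$
Therefore
$$P_n(\chi,W_{f'\boxtimes\phi})=Z_m(\chi,W_{f'},\Phi').\tag{2.4}$$

**The open orbit.** Define unipotent matrices by $\mathbf u_1=1$ and $\mathbf u_n=\mathrm{diag}(\mathbf u_m^\iota,1)\,u(\delta\,{}^te_1)$. For $h\in H_m$ and $x\in F^m$,
$$\mathbf u_n\begin{pmatrix}h&hx\\0&1\end{pmatrix}=\mathrm{diag}(\mathbf u_m^\iota h,1)\,u(x+\delta h^{-1}\,{}^te_1).\tag{2.5}$$
By induction, the mirabolic subgroup of $H_n$ maps isomorphically onto an open orbit $O_n^P\subset\mathrm{Fl}_n$. Equivalently, $h\mapsto(\bar B\mathbf u_nh,e_nh)$ is an analytic isomorphism of $H_n$ onto an open set $O_n\subset\mathrm{Fl}_n\times F^n$. Put
$$\gamma^+(\chi,\nu)=\prod_{i\le l,\ i+l\le n}\gamma_{il}.$$

**Proposition 2.1.** *If $\mathrm{supp}f\times\mathrm{supp}\,\Phi$ is a compact subset of $O_n$, then*
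$$\int_{H_n}f(\mathbf u_nh)\Phi(e_nh)\chi(h)\,dh=\pm\gamma^+(\chi,\nu)\,Z_n(\chi,W_f,\Phi).$$

*Proof.* The case $n=1$ is trivial. Take $\mathrm{Re}\,\chi\gg0$. By holomorphy in $\nu$, we may assume that all principal series below are irreducible.

First let $f=f'\boxtimes\phi$ be supported in $O_n^P$. Apply (2.4), (2.2), (2.3) and the induction hypothesis, in that order. This gives
$$\pm\gamma'\,P_n(\chi,W_f)=\int_{H_m}f'(\mathbf u_m^\iota h)\,\phi^\flat(h^{-1}\,{}^te_1)\,\chi(h)|h|^{-1}dh,\tag{2.6}$$
where
$$\gamma'=\chi(-1)^{m(m-1)/2}\,\gamma^+(\chi^{-1}|\cdot|,\widetilde{\nu'})\prod_{i\le l\le m}\gamma_{il}.$$

Use $\gamma(\xi,\psi)\gamma(\xi^{-1}|\cdot|,\psi)=\xi(-1)$ and $\gamma(\xi^c,\psi_E)=\xi(-1)\gamma(\xi,\psi_E)$. The middle factor of $\gamma'$ then cancels exactly the $\gamma_{il}$ with $i+l>n$, up to signs. Since $\chi_E(-1)=1$, only the $\lfloor m/2\rfloor$ diagonal cancellations contribute a factor $\chi(-1)$. As $\lfloor m/2\rfloor\equiv m(m-1)/2\pmod 2$, we get $\gamma'=\pm\gamma^+(\chi,\nu)$.

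By (2.5), the right side of (2.6) equals
$$\int_{H_m}\int_{F^m}f\left(\mathbf u_n\begin{pmatrix}h&y\\0&1\end{pmatrix}\right)\chi(h)|h|^{-1}dy\,dh.$$
Sums of such product sections are dense among the sections with compact support in $O_n^P$. So this formula for $P_n$ holds for all such sections. Inserting it in (2.1) proves the proposition. ∎

## 3. The non-vanishing hypothesis

Here $E/F=\mathbb C/\mathbb R$. Let $X_n\subset X_n^{\mathbb C}$ be the spaces of positive definite symmetric and Hermitian matrices. Matrices act on them by $Q\mapsto gQg^*$, and on rows and flags by right multiplication by $g^{-1}$. We view relative Lie algebra cochains as invariant differential forms with values in a representation. Recall that an invariant scalar form on a symmetric space is closed.

### 3.1. Thom forms

A *Thom form* is a closed $\mathrm{GL}_n(\mathbb R)^+$-invariant $n$-form $T$ on $X_n\times\mathbb R^n$ that is Schwartz along $\mathbb R^n$ and has nonzero fibre integral. Let $T^0$ be its component containing no $dx$. This is a closed invariant $n$-form on $X_n$ with values in $\mathcal S(\mathbb R^n)$.

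Our standard Thom form is
$$T=\int_{\mathbb R^n}e^{2\pi\mathrm ixy-\pi\,{}^tyQ^{-1}y}\bigwedge_{a=1}^n\Big(dx_a+\tfrac{\mathrm i}2({}^ty\,dQ^{-1})_a\Big)\,dy.\tag{3.1}$$
It is the integral over $y$ of the pullback of the closed holomorphic form $e^{2\pi\mathrm i\zeta y}d\zeta\wedge dy$ under $\zeta=x+\frac{\mathrm i}2\,{}^tyQ^{-1}$. So it is closed, and $h^*T=\mathrm{sgn}(\det h)T$. Its fibre integral is $1$.

**Lemma 3.1.** *Any Thom form $T'$ is a nonzero multiple of $T$ plus $d\eta$, where $\eta$ is invariant and Schwartz along $\mathbb R^n$.*

*Proof.* Pull back $T(x)\wedge T'(x')$ by the rotations
$$(x,x')\mapsto(x\cos\theta-x'\sin\theta,\ x\sin\theta+x'\cos\theta),\qquad0\le\theta\le\pi/2.$$
These commute with the group action. Integrate over $x'$. At $\theta=0$ and $\theta=\pi/2$ we obtain nonzero multiples of $T$ and $T'$. Integration over $\theta$ gives $\eta$. ∎

### 3.2. The cocycle

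Let $\pi_n$ be the space of smooth $(b,0)$-forms on $\mathrm{Fl}_n$. It equals $I(\nu)$ with $\nu_i=(\bar z/|z|)^{2\rho_i}$. This is the tempered representation with cohomology for trivial coefficients.

The invariant $\pi_n$-valued $b$-forms on $X_n^{\mathbb C}$ form a line. Indeed, since $\pi_n$ is unitary they are its cohomology in the bottom degree [Cl, Lemme 3.14]. Since $\tilde\nu=\nu$, the involution $\iota$ acts on this line, by a sign.

For a flag represented by $g$, let $G_i(Q,g)$ be the Gram determinant of the first $i$ rows of $g$ with respect to $Q$. Let $\partial$ be the holomorphic differential along $\mathrm{Fl}_n$, and $d_X$ the differential in $Q$. Using local holomorphic representatives $g$, put
$$\mathsf c_i=d_X\partial\log G_i,\qquad \mathbf a_n=\mathsf c_1\mathsf c_2^2\cdots\mathsf c_{n-1}^{n-1}.$$
A change of representative changes $\log G_i$ by a function independent of $Q$. So $\mathsf c_i$ is globally defined, invariant and $d_X$-closed. Hence $\mathbf a_n$ is a closed invariant $\pi_n$-valued $b$-form. It has no component in the direction of scaling of $Q$.

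For $\pi_n$ and $\chi=\mathrm{sgn}^n|\cdot|^s$, the factors in (2.2) are $\gamma(s,\mathrm{sgn})$ and $\gamma(s,(\bar z/z)^{l-i})$ with $l>i$. They are finite and nonzero at $s=0$ and $s=1$. By (2.2), (2.3) and convergence at $s=1$, the integral $Z_n$ is regular at $s=0$. We thus have continuous functionals
$$z_n(f,\Phi)=Z_n(\mathrm{sgn}^n,W_f,\Phi),\qquad \ell_n(f)=P_n(\mathrm{sgn}^n|\cdot|,W_f).$$
They are invariant under $\mathrm{GL}_n(\mathbb R)^+$ and $\mathrm{GL}_{n-1}(\mathbb R)^+$ respectively. The second is the Flicker–Rallis integral of [W], with the other sign character.

**Theorem 3.2.** *For all $n\ge1$, the invariant top degree form $z_n(\mathbf a_n\wedge T^0)$ on $X_n$ is nonzero.*

*Proof.* For $n=1$, the form $T^0$ at $Q=1$ is a nonzero multiple of $xe^{-\pi x^2}dQ$, and $\int xe^{-\pi x^2}\mathrm{sgn}(x)\,d^\times x\neq0$.

Let $n\ge2$ and assume the result for $m=n-1$. Embed $X_m$ in $X_n$ by $Q\mapsto\mathrm{diag}(Q,1)$. Note that $\dim X_m=b$.

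*Step 1: we move $\mathbf a_n|_{X_m}$ into the open cell.* At the flag $\mathrm{diag}(g,1)u(z)$, the first $m$ rows have Gram matrix $g(Q+zz^*)g^*$. Thus
$$\mathsf c_m=d_X\partial\log(1+r),\qquad r=z^*Q^{-1}z.$$
Here $z$ is an affine coordinate on the space $\mathbb P^m$ of hyperplanes.

Choose a smooth function $\varphi$ on $[0,\infty)$ with $\varphi(r)=\log r$ for $r\ge1$. Then $\varphi(r)-\log(1+r)$ extends to a smooth invariant function on $X_m\times\mathbb P^m$. Hence $\mathsf c'=d_X\partial\varphi(r)$ extends smoothly, and differs from $\mathsf c_m$ by $d_X$ of an invariant form.

Let $d$ be the total differential. In coordinates $z=z_a\cdot(\zeta_1,\dots,1,\dots,\zeta_m)$, the form $d\partial\log r$ lies in the ideal generated by the $m-1$ differentials $d\zeta_i$. So its $m$-th power vanishes. Therefore both $\vartheta=(d\partial\varphi(r))^m$ and $\mathsf c'^m$ are supported in $\{r\le1\}$.

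For $i<m$, on the open cell, $\mathsf c_i$ differs from the corresponding form for $\mathrm{Fl}_m$ by
$$d_X\partial\log\frac{G_i(Q+zz^*,g)}{G_i(Q,g)}.$$
The ratio is a smooth invariant function on the cell. After multiplication by $\mathsf c'^m$, all these forms extend by zero to $\mathrm{Fl}_n$. So
$$\mathbf a_n|_{X_m}=\mathbf a_m\wedge\mathsf c'^m+d_X\eta$$
for an invariant $\pi_n$-valued form $\eta$. The scalar form $\ell_n(\eta)$ is invariant, hence closed. Thus
$$\ell_n(\mathbf a_n|_{X_m})=\ell_n(\mathbf a_m\wedge\mathsf c'^m).\tag{3.2}$$

*Step 2: $\ell_n(\mathbf a_n|_{X_m})\ne0$.* The form $\vartheta$ on $X_m\times\mathbb C^m$ is closed and invariant. By Stokes' theorem on $\mathbb P^m$, its fibre integral equals $\int(\bar\partial\partial\log(1+r))^m$, which is nonzero.

Write $z=x+\delta y$ and integrate $\vartheta$ over $x$. This gives a closed invariant $m$-form on $X_m\times\mathbb R^m$, with compact support and nonzero integral along the fibres. Applying $\iota$ converts columns to rows and gives a Thom form $T'$.

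Since $\vartheta$ is divisible by $dz_1\wedge\dots\wedge dz_m$, its restriction to constant $y$ equals that of $\mathsf c'^m$. Identifying $\phi(z)\,dz$ with $\phi$, we get $T'^0=\pm((\mathsf c'^m)^\flat)^\iota$.

The values of $\mathbf a_m\wedge\mathsf c'^m$ are finite sums of sections $f'\boxtimes\phi$. Here $I(\nu')$ is the twist of $\pi_m$ by $\bar z/|z|$, which restricts to $\mathrm{sgn}$ on $\mathbb R^\times$. By (2.4), (2.2) and (2.3), the right side of (3.2) is therefore a nonzero multiple of $z_m(\mathbf a_m\wedge T'^0)$.

By Lemma 3.1, this is a nonzero multiple of $z_m(\mathbf a_m\wedge T^0)$, because the exact term again contributes the differential of an invariant scalar form. It is nonzero by induction.

*Step 3: conclusion.* The Fourier transform of $T^0$ can be read from (3.1). After applying $\iota$, it is a nonzero multiple of
$$\Upsilon(x)=e^{-\pi xQ\,{}^tx}\bigwedge_a(x\,dQ)_a.$$
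By (2.2) and (2.3), it suffices to show that $Z_n(\mathrm{sgn}^n|\cdot|)$ is nonzero on $\mathbf a_n\wedge\Upsilon$.

Evaluate at $Q=1$, and use (2.1) with $g_x\in|x|\,\mathrm{SO}(n)$. The tensor $\mathbf a_n\wedge\Upsilon$ is $\mathrm{SO}(n)$-invariant, and positive scalars act trivially on $\pi_n$. The result is
$$\Big(\int_{\mathbb R^n}|x|^ne^{-\pi|x|^2}dx\Big)\ \ell_n(\mathbf a_n)\wedge dQ_{n1}\wedge\dots\wedge dQ_{nn}.$$
The forms $dQ_{na}$ cut out the tangent space of $X_m$. So this is nonzero by Step 2. ∎

## 4. All weights and all critical points

We remain at a real place $v$ and write $\mu,\mu',M$ for the components at $v$. Write $\mathbf u=\mathbf u_n$.

**Lemma 4.1.** *Fix $\nu$. For $s$ outside a countable set, the following holds. A continuous bilinear form on $I(\nu)\times\mathcal S(\mathbb R^n)$ that transforms under $\mathrm{GL}_n(\mathbb R)^+$ by $\det^{-s}$, and vanishes on data compactly supported in $O_n$, is zero.*

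*Proof.* To a point $(\mathcal F,x)\in\mathrm{Fl}_n\times\mathbb R^n$ attach the triple $(\mathcal F,\bar{\mathcal F},x)$. Choose a basis $\varepsilon_i$ adapted to both flags, and write $x=\sum x_i\varepsilon_i$. There are finitely many complex orbits of triples, because the diagonal torus has finitely many orbits on vectors. Hence there are finitely many real orbits.

Call a triple *generic* if the flags are opposite and all $x_i\ne0$. Generic triples form a single free $\mathrm{GL}_n(\mathbb C)$-orbit. So the real generic triples form a single $\mathrm{GL}_n(\mathbb R)$-orbit.

For a nongeneric triple, there is an endomorphism $Y$ of trace $1$ that preserves both flags and kills $x$.

* If some $x_i=0$, take the projection onto $\varepsilon_i$.
* Otherwise some $\varepsilon_i$ precedes some $\varepsilon_l$ in both flags. Take $Y\varepsilon_i=\varepsilon_i$, $Y\varepsilon_l=-(x_i/x_l)\varepsilon_i$, and $Y=0$ on the other basis vectors.

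Then $(Y+\bar Y)/2$ has trace $1$ and lies in the Lie algebra of the real stabilizer. In particular, the free orbit $O_n$ is the generic one.

Our bilinear form is an equivariant distribution supported off $O_n$. Suppose it is nonzero, and take an orbit that is open in its support. By Bruhat's theory [Br], its leading transverse symbol there is an eigenvector of the stabilizer, with character $\det^{-s}$. This vector lies in one of countably many finite-dimensional representations that do not depend on $s$, namely the symmetric powers of the normal space with a fixed twist. The element of trace $1$ confines $s$ to a countable set. ∎

**Branching.** Let $m_0\in M$ be a lowest weight vector, so that $\bar b^{-1}m_0=\mu(\bar b)m_0$, where $\mu(\bar b)$ denotes the character given by $(\mu,\mu')$. For matrices $g,g'$ with rows $g_i,g_i'$, and a row $x$, put
$$A_i=\det(g_1,\dots,g_i,g'_1,\dots,g'_{n-i}),\qquad D_i=\det(g_1,\dots,g_{i-1},x,g'_1,\dots,g'_{n-i}).$$
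These relative invariants do not vanish at the generic triple $(\mathbf u,\mathbf u^c,e_n)$. Rescale them to be $1$ there. For $j=-w-k\in\mathcal J$ define
$$\mathsf B_j=A_n^{\mu_n}A_0^{\mu'_n}\prod_{i=1}^{n-1}A_i^{\mu_i-\mu_{i+1}-k}\prod_{i=1}^nD_i^k.\tag{4.1}$$
This is regular on $\mathrm{GL}_n\times\mathrm{GL}_n\times\mathbb A^n$, since $0\le k\le\kappa$. By purity it has weight $(\mu,\mu')$ under $\bar B\times\bar B$. Under the diagonal right action it transforms by $\det^{w+k}=\det^{-j}$.

By the Borel–Weil theorem there is a function $\beta_j(m,x)$, linear in $m\in M$ and polynomial in $x$, such that
$$\mathsf B_j(g,g^c,x)=\beta_j(g^{-1}m_0,x),\qquad \beta_j(hm,xh^{-1})=(\det h)^j\beta_j(m,x).\tag{4.2}$$
When $\delta$ comes from the number field $E$, the function $\beta_j$ is defined over $K$.

**Translation.** Put $\nu_i^0=(z\bar z)^{\rho_i}$ and $\nu_i^\mu=z^{\mu_i}\bar z^{\mu'_i}\nu_i^0$. The representations $I(\nu^0)$ and $I(\nu^\mu)$ have unique irreducible quotients. These are $\pi_n$ and $\Pi_v$, and $f\mapsto W_f$ realizes the quotient maps [LLS, §2].

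Consider the equivariant map
$$I(\nu^0)\to I(\nu^\mu)\otimes M,\qquad f\mapsto\big(g\mapsto f(g)\,g^{-1}m_0\big).$$
The summand of $\Pi_v\otimes M$ with the infinitesimal character of $\pi_n$ is irreducible, by the translation principle [Zu]. So the map descends to a map of Whittaker models
$$\jmath:\mathcal W(\pi_n)\to\mathcal W(\Pi_v)\otimes M.$$
If $\jmath W=\sum W_i\otimes m_i$, write $\beta_j(\jmath W\otimes\Phi)=\sum W_i\otimes\beta_j(m_i,\cdot)\Phi$.

Fix an invariant volume form on $X_n$. Define $\mathbf w_j\in\mathcal W(\Pi_v)\otimes\mathcal S(\mathbb R^n)$ by
$$\beta_j(\jmath\mathbf a_n\wedge T^0)|_{Q=1}=\mathbf w_j\cdot\mathrm{vol}.$$
Under $\mathrm O(n)$, the objects $T$, $\mathrm{vol}$ and $\beta_j$ transform by $\det$, $\det^{n+1}$ and $\det^j$. So $\mathbf w_j$ transforms by $\det^{n+j}$.

Put $\mathfrak d=\mathrm{Nm}(2\delta)$, and let $b'$ be the number of pairs $i<l$ with $i+l\le n$.

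**Proposition 4.2.** *Let $\chi\in\{1,\mathrm{sgn}\}$. If $\chi(-1)\ne(-1)^{n+j}$, then $Z_n(\chi|\cdot|^s,\mathbf w_j)=0$. Otherwise it is regular at $s=j$, with value*
$$C_v\,\mathfrak d^{\,b'j}\prod_{i<l}\frac{\Gamma(m_{v,i,l}(j))}{(2\pi\mathrm i)^{m_{v,i,l}(j)}},$$
*where $C_v\ne0$ is independent of $j$.*

*Proof.* The first assertion follows from $\mathrm O(n)$-equivariance. For the second, put $\chi_s=\mathrm{sgn}^n|\cdot|^s$, so that $\chi|\cdot|^{j+s}=\chi_sx^j$. We claim that
$$Z_n(\chi_sx^j,\beta_j(\jmath W_f\otimes\Phi))=\pm\frac{\gamma^+(\chi_s,\nu^0)}{\gamma^+(\chi_sx^j,\nu^\mu)}\,Z_n(\chi_s,W_f,\Phi)\tag{4.3}$$
for all $f\in I(\nu^0)$ and all $\Phi$, with a sign independent of $j$.

On induced sections, $\beta_j\circ\jmath$ is multiplication by $\mathsf B_j$. At $(\mathbf uh,e_nh)$ this function equals $(\det h)^{-j}$. So for data supported in $O_n$, the two open orbit integrals in Proposition 2.1 coincide, and (4.3) holds. Both sides of (4.3) have the same equivariance. Lemma 4.1 and analytic continuation prove the claim.

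Integration by parts in Tate's functional equation gives the following recursions. For $\xi=|x|^a\mathrm{sgn}^\epsilon$,
$$\frac{\gamma(\xi,\psi)}{\gamma(\xi x,\psi)}=\frac a{2\pi\mathrm i}.$$
For $\xi=z^a\bar z^{a'}$,
$$\frac{\gamma(\xi,\psi_E)}{\gamma(\xi z,\psi_E)}=\frac{2\delta a}{2\pi\mathrm i},\qquad \frac{\gamma(\xi,\psi_E)}{\gamma(\xi\bar z,\psi_E)}=\frac{-2\delta a'}{2\pi\mathrm i}.$$
So the ratio in (4.3) is a nonzero constant times
$$\mathfrak d^{\,b'j}\prod_{i+i'\le n}(2\pi\mathrm i)^{-(j+\mu_i+\mu'_{i'})}\,\frac{\Gamma(s+\rho_i+\rho_{i'}+j+\mu_i+\mu'_{i'})}{\Gamma(s+\rho_i+\rho_{i'})},$$
where the product is over ordered pairs. Put $l=n+1-i'$, so that $l>i$. At $s=0$ the two Gamma arguments are the positive integers $m_{v,i,l}(j)$ and $l-i$. Now apply (4.3) to $\mathbf a_n\wedge T^0$ and use Theorem 3.2. ∎

## 5. Integral Eisenstein classes

We return to number fields. Fix a nonzero $\delta\in\mathcal O_E$ with $\delta^c=-\delta$. Put $H=\mathrm{GL}_{n/F}$ and $V=F^n$. Let $H(F)^+$ be the subgroup with totally positive determinant.

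Write $X=\prod_{v\mid\infty}X_n=X^1\times\mathbb R_+$, where $X^1$ is defined by $\prod_v\det Q_v=1$. From now on $T$ is the product of the forms (3.1), a $dn$-form on $X\times V_{\mathbb R}$. Likewise $\beta_j$ and $\mathsf B_j$ denote products over the real places.

Call $\Phi\in C_c^\infty(\mathbb A_{F,f}^n)$ *admissible* if it is $\mathbb Z$-valued, $\Phi(0)=0$, and $\int\Phi=0$. Let $\Gamma\subset H(F)^+$ be a torsion-free arithmetic group fixing such a $\Phi$. Define
$$\mathrm{Eis}(\Phi)=\int_{\mathbb R_+}\sum_{\xi\in V}\Phi(\xi)\,T^0(\xi)\otimes\mathrm{ev}_\xi,$$
where $\mathrm{ev}_\xi$ evaluates polynomials at $\xi$.

The sum decays rapidly as $Q$ is scaled to infinity, because $\Phi(0)=0$. It decays rapidly as $Q$ is scaled to $0$, by Poisson summation and $\int\Phi=0$. These estimates are polynomial in $Q\in X^1$. So $\mathrm{Eis}(\Phi)$ is a closed $(dn-1)$-form of moderate growth on $\Gamma\backslash X^1$, with values in the dual of the polynomials.

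Let $L\subset V$ be a $\Gamma$-stable lattice of periods of $\Phi$. Let $\xi_0\in V$, and let $R\subset\mathbb C$ be a subring. Let $\mathcal P$ be the module of polynomials on $V_{\mathbb R}$ that are $R$-valued on $\xi_0+L$.

**Proposition 5.1.** *Suppose that $\mathcal P$ is $\Gamma$-stable and that its elements are $R$-valued on $V\cap\mathrm{supp}\,\Phi$. Then the periods of $\mathrm{Eis}(\Phi)$ over $H_{dn-1}(\Gamma\backslash X^1,\mathcal P)$ lie in $R$.*

*Proof.* We express each period as a linking number.

The module $\mathcal P$ has an $R$-basis of products of binomial polynomials in coordinates for $L$. In one variable, the difference operator is surjective with kernel $R$. By the Künneth formula, $H_i(L,\mathcal P)=0$ for $i<dn$. The Hochschild–Serre spectral sequence then gives $H_{dn-1}(\mathcal T,\mathcal P)=0$ for the torus bundle
$$\mathcal T=(\Gamma\ltimes L)\backslash(X^1\times V_{\mathbb R}).$$
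So a cycle $\mathfrak z$ on $\Gamma\backslash X^1$, placed on the zero section, bounds a smooth $dn$-chain $\mathfrak c$ with coefficients in $\mathcal P$.

The support of $\Phi$ defines a submanifold $S\subset\mathcal T$ of codimension $dn$, disjoint from the zero section. We may take the simplices of $\mathfrak c$ transverse to $S$, with their proper faces disjoint from $S$.

On $\mathcal T\times\mathbb R_+$, with coordinates $(Q,x,y)$, consider the closed form
$$\Theta=\sum_\xi\Phi(\xi)\,T(y^2Q,\xi-x)\otimes\mathrm{ev}_\xi.$$
By Stokes' theorem,
$$\pm\int_{\mathfrak z}\mathrm{Eis}(\Phi)=\lim_{y\to\infty}\int_{\mathfrak c}\Theta_y-\lim_{y\to0}\int_{\mathfrak c}\Theta_y.$$
The second limit is $0$ by Poisson summation.

For fixed $y$, invariance gives $T(y^2Q,\xi-x)=T(Q,y(\xi-x))$. As $y\to\infty$ this concentrates on $x=\xi$, with fibre integral $1$. So the first limit is a finite sum of terms $\pm\Phi(\xi)P(\xi)$. There is one term for each intersection of $S$ with a simplex, and $P\in\mathcal P$ is the coefficient of that simplex. This sum lies in $R$. ∎

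## 6. The global pairing

### 6.1. The period

Let $\mathbf a$ be a nonzero multiple of $\bigwedge_v\jmath\mathbf a_n$, to be normalized in Proposition 6.1. By Proposition 4.2 it is nonzero. So it generates the one-dimensional cohomology of $\Pi_\infty\otimes M$ in degree $db$.

For $W\in\mathcal W(\Pi_f)$, let $\varphi_{W_\infty\otimes W}$ be the cusp form with Whittaker function $W_\infty\otimes W$. Apply the functional $W_\infty\mapsto\varphi_{W_\infty\otimes W}(g_f)$ to $\mathbf a$. This gives a closed, rapidly decreasing, $M$-valued form $\omega_W(\cdot,g_f)$ on the tower
$$Y=\mathrm{GL}_n(E)\backslash\mathrm{GL}_n(\mathbb A_E)/\mathrm U(n)^d\,\mathbb R_+.$$
Rapidly decreasing forms compute compactly supported cohomology [Bo, §5]. So we obtain an equivariant map $W\mapsto[\omega_W]\in H_c^{db}(Y,M)$.

For $\sigma\in\mathrm{Aut}(\mathbb C/K)$, define $a_\sigma\in\widehat{\mathbb Z}^\times$ by $\sigma\psi(x)=\psi(a_\sigma x)$ on the finite adeles. Put
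$$t_\sigma=\mathrm{diag}(a_\sigma^{n-1},\dots,a_\sigma,1),\qquad W^\sigma(g)=\sigma(W(t_\sigma^{-1}g)).$$
The vectors fixed by all $\sigma$ form a $K$-structure on $\mathcal W(\Pi_f)$. The representation $\Pi_f$ occurs once in $H_c^{db}(Y,M)$, by [Cl, Fr] and strong multiplicity one. Hence there is $\Omega\in\mathbb C^\times$ such that $[\omega_W]/\Omega$ is $K$-rational whenever $W$ is. This is the Betti–Whittaker period of [RS].

### 6.2. The cup product

Let $\Phi$ be admissible. Let $U\subset H(\mathbb A_{F,f})$ be a neat compact open subgroup fixing $W$ and $\Phi$. For $h\in H(\mathbb A_{F,f})$, put $\Gamma_h=H(F)^+\cap hUh^{-1}$ and $(h\Phi)(\xi)=\Phi(\xi h)$. Define
$$I_j(W,\Phi;h)=\int_{\Gamma_h\backslash X^1}\big\langle\beta_j(\omega_W(\cdot,h),\cdot)\wedge\mathrm{Eis}(h\Phi)\big\rangle.$$
The degrees add up, since $db+(dn-1)=\dim X^1$.

The map from $\Gamma_h\backslash X^1$ to $Y$ at finite level is proper. Since $\mathrm{Eis}$ has moderate growth, Stokes' theorem lets us replace $\omega_W$ by a compactly supported representative. Let $\mathfrak z_h\in H_{dn-1}(\Gamma_h\backslash X^1,M)$ be the Poincaré dual of the pullback of $[\omega_W]/\Omega$. Then
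$$I_j(W,\Phi;h)/\Omega=\pm\int_{\beta_j(\mathfrak z_h)}\mathrm{Eis}(h\Phi).\tag{6.1}$$
Proposition 5.1 with $R=K$ gives
$$\sigma(I_j(W,\Phi;h)/\Omega)=I_j(W^\sigma,\Phi;h)/\Omega.\tag{6.2}$$

Let $Z_f$ be the product of the local integrals over the finite places. Here we use rational Haar measures, standard at almost all places.

**Proposition 6.1.** *The generator $\mathbf a$ can be normalized, depending only on $E$ and $\mu$, so that the following holds. For $j\in\mathcal J$ and $\chi$ of finite order and trivial on $\det U$,*
$$\sum_{h\in H(F)^+\backslash H(\mathbb A_{F,f})/U}\chi(h)|h|^jI_j(W,\Phi;h)=\frac{\mathrm N_{F/\mathbb Q}(\mathfrak d)^{b'j}\,\mathcal E_\infty(j)}{\mathrm{vol}(U)}\,Z_f(\chi|\cdot|^s,W,\Phi)\big|_{s=j}$$
*if $(j,\chi)$ is critical. In that case $Z_f$ is regular at $j$. Otherwise the sum is $0$.*

*Proof.* Write $\bigotimes_v\mathbf w_j=\sum_iW_i\otimes\Phi_i$. Use (4.2), the invariance of $T$, and $H(\mathbb A_F)=H(F)H(F_\infty)^+H(\mathbb A_{F,f})$. They show that the left side is a fixed measure constant times $\mathrm{vol}(U)^{-1}$ times the value at $s=j$ of
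$$\sum_i\int_{H(F)\backslash H(\mathbb A_F)}\varphi_{W_i\otimes W}(h)\sum_{\xi\ne0}(\Phi_i\otimes\Phi)(\xi h)\,\chi(h)|h|^s\,dh.$$
This integral is entire, since the cusp form decays modulo the centre and the theta series decays along $\mathbb R_+$.

For $\mathrm{Re}\,s\gg0$ it unfolds to the product of the local integrals [Fl1]. Proposition 4.2 evaluates the archimedean factors. In the critical case they are nonzero at $j$, so $Z_f$ is regular there. Absorb the measure constant and $\prod_vC_v$ into $\mathbf a$. ∎

## 7. Proof of Theorem A

Let $q$ be a finite place of $F$, with uniformizer $\varpi_q$ and residue cardinality $\mathrm Nq$. The local integrals span the fractional ideal of $\mathbb C[\mathrm Nq^{\pm s}]$ generated by the Asai $L$-factor. This is due to Flicker, Kable, Anandavardhanan–Rajan, Matringe and Henniart (see [BP, §1]), and to [JPSS] at split places. So the quotients $Z_q^\natural=Z_q/L_q$ are Laurent polynomials, and they span $\mathbb C[\mathrm Nq^{\pm s}]$.

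Apply $\sigma$ to the coefficients of $Z_q$, and substitute $h\mapsto t_\sigma^{-1}h$. We have $e_nt_\sigma=e_n$ and $\det t_\sigma=a_\sigma^b$. So $\sigma$ carries the fractional ideal for $\chi$ to that for $\chi^\sigma$, and
$$\sigma Z_q^\natural(\chi|\cdot|^s,W,\Phi)=\chi_q^\sigma(a_\sigma)^{-b}\,Z_q^\natural(\chi^\sigma|\cdot|^s,W^\sigma,\Phi)\tag{7.1}$$
for $\mathbb Z$-valued $\Phi$.

**Lemma 7.1.** *Let $\xi=\chi_q|\cdot|^{s}$ for some $s\in\mathbb C$.*

1. *If $Z_q^\natural(\xi,W,\Phi)=0$ whenever $\Phi(0)=0$, then $\Pi_q^\vee\cong\Pi_q^c\otimes\xi\circ\mathrm{Nm}$, and $\omega_{\Pi_q}\xi^n$ is trivial on $F_q^\times$.*
2. *If $Z_q^\natural(\xi,W,\Phi)=0$ whenever $\int\Phi=0$, the same holds with $\xi|\cdot|^{-1}$ in place of $\xi$.*

*Proof.* In case 1, $Z_q^\natural=\ell(W)\Phi(0)$, where $\ell\ne0$ and $\ell(hW)=\xi(h)^{-1}\ell(W)$. This gives the statement on central characters. It also shows that the twist of $\Pi_q$ by an extension of $\xi$ is $\mathrm{GL}_n(F_q)$-distinguished. Such a representation is conjugate self-dual, by [Fl2] at nonsplit places and trivially at split places. Case 2 is the same, using $\int h\Phi=|h|^{-1}\int\Phi$. ∎

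Let $(j,\chi)$ be as in Theorem A, and take $s=j$. By central characters, a global isomorphism $\Pi^\vee\cong\Pi^c\otimes(\chi|\cdot|^a)\circ\mathrm{Nm}$ forces $a=-w$. Since $j-1\ne-w$, strong multiplicity one shows that the conclusion of case 2 fails at infinitely many $q$.

The conclusion of case 1 also fails at infinitely many $q$. This follows in the same way, unless $j=-w$ and $\chi$ is exceptional. In that case $n$ is odd by hypothesis. The Hecke character $\omega_\Pi\chi^n|\cdot|^{-nw}$ of $F$ is then odd at the real places, so it is nontrivial at infinitely many $q$.

Using two distinct such places, we find factorizable $W$ and admissible $\Phi$ with
$$Z^\natural=\prod_qZ_q^\natural(\chi|\cdot|^j,W_q,\Phi_q)\ne0.$$
By Proposition 6.1, $L(s,\chi)$ is regular at $j$. By (7.1), the same holds for $\chi^\sigma$. Proposition 6.1, (6.2) and (7.1) give
$$\sigma\left(\frac{\mathcal E_\infty(j)L(j,\chi)}\Omega\right)\sigma(Z^\natural)=\frac{\mathcal E_\infty(j)L(j,\chi^\sigma)}\Omega\,\chi^\sigma(a_\sigma)^b\,\sigma(Z^\natural).$$
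Cancel $\sigma(Z^\natural)$ and use $\sigma G(\chi)=\chi^\sigma(a_\sigma)G(\chi^\sigma)$. ∎

## 8. Proof of Theorem B

We enlarge $K$ by a finite extension when needed. Let $\mathcal O$ be the ring of integers of its $p$-adic completion, and put $R=K\cap\mathcal O$. The letter $C$ denotes constants independent of the level $r$.

### 8.1. Data away from $p$

For $q\nmid p$ and unramified $\chi_q$, the integral $Z_q^\natural$ is a Laurent polynomial in $\mathsf X=\chi(\varpi_q)\mathrm Nq^{-s}$. By (7.1), it lies in $K[\mathsf X^{\pm1}]$ for $K$-rational data.

Let $\mathfrak j_q$ be the $K$-span of these polynomials for $K$-rational data with $\int\Phi=0$. It is an ideal, since translating the data multiplies $Z_q^\natural$ by powers of $\mathsf X$. Choose a finite sum of data with $Z_q^\natural=1$, and replace each $\Phi$ by $\Phi-\mathrm Nq^n\,\Phi(\varpi_q^{-1}\cdot)$. This shows that
$$1-\omega_\Pi(\varpi_q)\,\mathrm Nq^n\,\mathsf X^n\in\mathfrak j_q.\tag{8.1}$$

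**Lemma 8.1.** *The ideal $\mathfrak a\subset\Lambda$ generated by all $P([\varpi_q])$, with $q\nmid p$ and $P\in\mathfrak j_q$, contains every $\lambda$ allowed in Theorem B.*

*Proof.* On $\mathbb A_F^\times$ we have $\omega_\Pi=\omega_0|\cdot|^{nw}$, with $\omega_0$ of finite order $e$. By (8.1), $\mathfrak a$ contains
$$1-(\mathcal N(g)^{w-1}[g])^{ne}$$
for $g=\varpi_q$. These $g$ are dense in $\mathcal G$, and ideals of $\mathcal O[[\mathcal G]]$ are closed. So $\mathfrak a$ contains this element for every $g\in\mathcal G$.

Hence $\Lambda/\mathfrak a$ is a quotient of the group algebra of the finite group $\mathcal G/\mathcal G^{ne}$. It is a finite product of fields, and its points have the form $\chi\mathcal N^{1-w}$ with $\chi$ of finite order.

At such a point, case 2 of Lemma 7.1 applies for all $q\nmid p$, with $s=1-w$. So $\chi$ is exceptional, by strong multiplicity one. Thus $\lambda$ vanishes in $\Lambda/\mathfrak a$. ∎

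By convolution, it suffices to prove Theorem B for $\lambda=P([\varpi_q])$. Choose a finite sum of $K$-rational data $W^p\otimes\Phi^p$ away from $p$, with normalized integral $P$ at $q$ and $1$ elsewhere. We take each $\Phi^p$ to be $\mathbb Z$-valued with integral $0$. We suppress the finite sum in the notation. Fix a sufficiently small level $U^p$.

### 8.2. Data at $p$

Write $\mathcal O_{E,p}=\mathcal O_E\otimes\mathbb Z_p$, and similarly for $F$. Put $N_0=N(\mathcal O_{E,p})$ and $N_r=t^rN_0t^{-r}$.

Let $f_0\in\bigotimes_{v\mid p}I(\nu_v)$ be supported on $\bar BN_0$ and equal to $1$ on $N_0$. For some $a\ge1$ it is fixed by
$$\mathrm{Iw}=\{g\in\mathrm{GL}_n(\mathcal O_{E,p}):g\bmod p^a\in N\}.$$

The inducing character $\alpha=\prod_i\nu_i|\cdot|^{-\rho_i}$ has algebraic values, since up to a modulus character it occurs in a Jacquet module defined over $K$. Enlarge $K$ so that $\alpha$ and the measures are $K$-valued, and so that $K$ contains the $p^a$-th roots of unity. The Jacquet integral stabilizes to a finite sum. Conjugating its variable by $t_\sigma$ gives $W_{f_0}^\sigma=\alpha(t_\sigma)^{-1}W_{f_0}=W_{f_0}$. So $W_{f_0}$ is a $K$-rational vector of $\mathcal W(\Pi_p)$.

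For large $r$, put
$$f_r=\alpha(t)^{-r}\,(\mathbf u^{-1}t^r)\cdot f_0,\qquad \Phi_r=\mathbf 1_{e_n+p^r\mathcal O_{F,p}^n},\qquad W_r=W^p\otimes W_{f_r}.$$
The section $f_r$ is supported on $\bar BN_r\mathbf u$, and $f_r(\mathbf u)=1$. The function $\Phi^p\otimes\Phi_r$ is admissible.

As $r$ grows, $\mathrm{supp}f_r\times\mathrm{supp}\,\Phi_r$ shrinks to the base point of the open orbit. Let $U_r\subset H(F\otimes\mathbb Q_p)$ be its preimage under the orbit map. That map is an analytic isomorphism, so $U_r\subset1+p^{r-C_0}M_n(\mathcal O_{F,p})$ for a constant $C_0$.

For $h\in U_r$, the element $\mathbf uh\mathbf u^{-1}$ lies in $\bar BN_r$ and is close to $1$. Its $\bar B$-component is therefore $1$ modulo $p^a$, and it stays so after applying $x\mapsto t^{-r}xt^r$. With the Iwahori factorization of $\mathrm{Iw}$, this shows that
$$U_r=\{h\in\mathrm{GL}_n(\mathcal O_{F,p})\cap\mathbf u^{-1}t^r\,\mathrm{Iw}\,t^{-r}\mathbf u:\ e_nh\equiv e_n\bmod p^r\}.$$
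So $U_r$ is a group, and it fixes $f_r$ and $\Phi_r$. If $\chi$ is trivial on $\det U_r$, the open orbit integral in Proposition 2.1 equals $\mathrm{vol}(U_r)$.

### 8.3. Interpolation

Let $\mathcal G_r\subset\mathcal G$ be the image of $1+p^{r-C_0}\mathcal O_{F,p}$. For $j\in\mathcal J$ and a function $\phi$ on $\mathcal G/\mathcal G_r$, define
$$\mathcal D_j(\phi)=\frac1\Omega\sum_{h\in H(F)^+\backslash H(\mathbb A_{F,f})/U^pU_r}\phi(\det h)\,|h|^j\,I_j(W_r,\Phi^p\otimes\Phi_r;h).$$
This is algebraic when $\phi$ is, by (6.2).

Take $\phi=\chi$, and apply Propositions 6.1 and 2.1. The factor $\mathrm{vol}(U_r)$ cancels. Changing $\psi_E$ to $\psi\circ\mathrm{Tr}$ gives
$$\gamma^+(\chi_v|\cdot|^s,\nu_v)^{-1}=c_v\,(\chi_v|\cdot|^s)(\mathfrak d)^{b'}\,\gamma(s,V_v^+\otimes\chi_v,\psi_v)^{-1},$$
with $c_v\in\overline{\mathbb Q}^\times$ independent of $\chi$ and $s$. Let $\mathfrak d_p$ be the idele equal to $\mathfrak d$ above $p$ and to $1$ elsewhere. We obtain
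$$\mathcal D_j(\chi)=c_0\,(\chi\mathcal N^j)(\mathfrak d_p)^{b'}\,\lambda(\chi\mathcal N^j)\,\mathcal L(j,\chi),\tag{8.2}$$
with $c_0\in\overline{\mathbb Q}^\times$ independent of $r$, $j$ and $\chi$.

The polynomial (8.1) does not vanish at $s=j$, since $j\ne1-w$. Choosing it for $P$ shows that $\mathcal L(j,\chi)$ is finite and algebraic.

The right side of (8.2) does not depend on $r$. Hence each $\mathcal D_j$ is a well-defined functional on the locally constant functions on $\mathcal G$.

### 8.4. Congruences

Put $j_0=-w-\kappa$.

**Proposition 8.2.** *Let $x\in\mathcal G$, let $\theta\in\mathbb Z$ satisfy $\theta\equiv\mathcal N(x)\bmod p^{r-C_0}$, and let $0\le e\le\kappa$. Then*
$$v_p\left(\sum_{k=0}^e\binom ek(-\theta)^{e-k}\,\mathcal D_{j_0+k}(\mathbf 1_{x\mathcal G_r})\right)\ge r(e-\varsigma)-C.$$

*Proof.* Let $\mathcal M$ be the $\mathcal O$-span of $N_0m_0$ in the $p$-adic completion of $M$. It is an $\mathrm{Iw}$-stable lattice. For some $C$, the class $[\omega_{W^p\otimes W_{f_0}}]/\Omega$ comes from compactly supported cohomology at level $\mathrm{Iw}$, with coefficients in the local system defined by $p^{-C}\mathcal M$.

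Right translation by $g\in\mathrm{GL}_n(E\otimes\mathbb Q_p)$ replaces $(\mathrm{Iw},\mathcal M)$ by $(g\,\mathrm{Iw}\,g^{-1},g\mathcal M)$. Also $t^{-r}m_0=\mu(t)^rm_0$. So $[\omega_{W_r}]/\Omega$ is integral for the lattice
$$p^{-C}(\alpha(t)\mu(t))^{-r}\mathcal M_r,\qquad \mathcal M_r=\sum_{g\in N_r\mathbf u}\mathcal O\,g^{-1}m_0.\tag{8.3}$$

By weak approximation, choose the representatives $h$ with $h_p=1$. Then $|h|=\mathcal N(\det h)$ is a rational $p$-adic unit. The cycle $\mathfrak z_h$ of (6.1) has coefficients in the $K$-rational vectors of (8.3).

By (6.1), the expression to be estimated is a sum over those $h$ with $\det h\in x\mathcal G_r$. Up to sign, the term for $h$ is the period of $\mathrm{Eis}(h\Phi^p\otimes\Phi_r)$ over $\beta^\sharp(\mathfrak z_h)$, where
$$\beta^\sharp=\sum_k\binom ek(-\theta)^{e-k}|h|^{j_0+k}\beta_{j_0+k}.$$
This map is $K$-rational and $\Gamma_h$-equivariant.

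By (4.1), $\mathsf B_{j_0+k}=\mathsf B_{j_0}\varrho^k$ for a rational function $\varrho$ that is regular and equal to $1$ at $(\mathbf u,\mathbf u^c,e_n)$. Therefore
$$\beta^\sharp(g^{-1}m_0,\xi)=|h|^{j_0}\,\mathsf B_{j_0}(g,g^c,\xi)\,\big(|h|\,\varrho(g,g^c,\xi)-\theta\big)^e.$$
Let $g\in N_r\mathbf u$ and $\xi\in e_n+p^r\mathcal O_{F,p}^n$. Then $\mathsf B_{j_0}$ is bounded, and both $\varrho-1$ and $|h|-\theta$ have valuation at least $r-C$. So $\beta^\sharp$ maps the lattice (8.3) to polynomials whose values on $e_n+p^r\mathcal O_{F,p}^n$ have valuation at least $r(e-\varsigma)-C$.

Apply Proposition 5.1 with $\xi_0=e_n$ and with a period lattice $L$ such that $L\otimes\mathbb Z_p=p^r\mathcal O_{F,p}^n$. Then $\mathcal P$ consists of the polynomials over $K$ that are integral on $e_n+p^r\mathcal O_{F,p}^n$, so its hypotheses hold. This gives the bound for each $h$, and hence for the sum. ∎

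### 8.5. End of the proof

Suppose $\varsigma=0$. The case $e=0$ of Proposition 8.2 says that $\mathcal D_{j_0}$ is a bounded measure. Expanding $y^k=((y-\theta)+\theta)^k$, the cases $e\ge1$ give
$$\mathcal D_{j_0+k}(\mathbf 1_{x\mathcal G_r})\equiv\theta^k\,\mathcal D_{j_0}(\mathbf 1_{x\mathcal G_r})\pmod{p^{r-C}}\qquad(0\le k\le\kappa).$$
Passing to the limit of Riemann sums, we get $\mathcal D_{j_0+k}=\mathcal N^k\mathcal D_{j_0}$. So the measure $\mathcal N^{-j_0}\mathcal D_{j_0}$ takes the value $\mathcal D_j(\chi)$ at $\chi\mathcal N^j$, for every $j\in\mathcal J$.

Divide this measure by the unit $c_0[\mathfrak d_p]^{b'}$ of $\Lambda$. By (8.2), the result is $L_p^\lambda$. It is unique, because a measure is determined by its values at the characters $\chi\mathcal N^{j_0}$.

Now suppose $\varsigma<\kappa+1$. Sum the estimate of Proposition 8.2 over the cosets $x\mathcal G_r$ lying over $\theta+p^{r-C_0}\mathbb Z_p$. This is the Amice–Vélu–Višik growth condition of order $\varsigma$ for the functional
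$$\phi(y)\,y^k\mapsto\mathcal D_{j_0+k}(\phi\circ\mathcal N)$$
on locally polynomial functions of degree at most $\kappa$ on $\mathbb Z_p^\times$. So the functional extends uniquely to a distribution of order $\varsigma$ [MTT, §I.11]. Multiply it by $y^{-j_0}$ and divide by the image of $c_0[\mathfrak d_p]^{b'}$, as before. ∎
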